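\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}
\title[KdV equation]{The inverse scattering transform for the KdV equation with step-like singular initial profiles: exact lifespan and uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the KdV equation for real initial data $q\in H^{-1}_{\loc}$ that lie in $H^{-1}$ near $+\infty$ and are arbitrary near $-\infty$. The lifespan is computed exactly from the negative spectrum of $-\partial_x^2+q$. Up to that time the solution is given by a Fredholm determinant and is unique without any condition at infinity. Beyond it no solution exists.
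\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper takes up the work of Grudsky, Remling and Rybkin \cite{GRR} on singular step-like solutions of the Korteweg--de Vries (KdV) equation, and asks how much of the initial profile can be left unrestricted. We study the problem
\begin{equation}\label{KdV}
\begin{cases}
\partial_tu-6u\partial_xu+\partial_x^3u=0,\\
u(x,0)=q(x)
\end{cases}
\end{equation}
for $x\in\R$, $t\ge0$, under the following assumption alone.

\begin{hypothesis}\label{hyp}
$q$ is a real distribution, and $\chi q\in H^{-1}(\R)$ for every smooth $\chi$ that vanishes near $-\infty$ and equals one near $+\infty$.
\end{hypothesis}

We denote by $X$ the space of such $q$, with the seminorms $\|\chi q\|_{H^{-1}}$. The operator $\LL_q=-\partial_x^2+q$ is in the limit point case at $+\infty$. If the same holds at $-\infty$, let $\sigma$ be the measure whose Stieltjes transform is the Green's function of $\LL_q$ at the origin, and put
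\begin{equation}\label{T}
M_t(q)=\int_{(-\infty,0]}e^{8t|\lambda|^{3/2}}d\sigma(\lambda),\qquad
T(q)=\sup\{t>0:M_t(q)<\infty\}.
\end{equation}
In the limit circle case we set $M_t(q)=\infty$. The supremum of the empty set is $0$.

Our goal is to show that $T(q)$ is exactly the lifespan. Theorem \ref{main} says that \eqref{KdV} has a solution on $\R\times[0,T)$ if and only if $T\le T(q)$. The solution is unique, is stable under approximation of $q$, and is given by
\begin{equation}\label{formula}
u(x,t)=v(x,t)-2\partial_x^2\log\det\left(1+\KK(x,t)\right).
\end{equation}
Here $v$ is the solution issuing from the right tail $\chi q$, and $\KK$ is a trace class operator carrying the remaining spectral data (Definition \ref{defK}). The lifespan is infinite if $\LL_q$ is bounded below, or if $q$ is white noise on $\R_-$. It equals $1/(6c)$ for profiles behaving like $cx$ at $-\infty$ (Corollary \ref{cor}).

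By a solution we mean a distributional solution, locally in $C_tH^{-1}_x\cap L^2_{x,t}$, whose Lax pair is compatible (Definition \ref{defsol}). This notion is local. It includes all classical solutions, all locally bounded weak solutions, and their limits in that space. Thus neither uniqueness nor nonexistence involves any assumption on $u$ at $\pm\infty$.

We now compare this with earlier work. Determinant formulas of this type go back to Dyson \cite{Dyson}; see also \cite{Poppe}. The main theorem of \cite{GRR} treats $q\in H^{-1}_{\loc}$ with $\LL_q\ge0$ and $q|_{\R_+}=0$. In that case $T(q)=\infty$, one may take $v=0$, and \eqref{formula} is the formula of \cite{GRR}. For locally integrable step-like data, Grudsky and Rybkin \cite{GR15,GR20} obtained classical solutions when $\sup_{|I|=1}\int_I\max(-q,0)<\infty$ and $\int^\infty x^{5/2}|q|<\infty$. Rybkin \cite{Ryb26} has treated $L^1\cap L^2$ data supported on $\R_+$. Killip and Vi\c{s}an \cite{KV} proved well-posedness in $H^{-1}(\R)$. Their result is optimal in the Sobolev scale \cite{Mol}, and we use it to obtain $v$. All these classes satisfy Hypothesis \ref{hyp} with $T(q)=\infty$.

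Data that do not decay at $+\infty$ are outside our existence theorem; see \cite{Laurens,KMV,KKZ}. Of these works, that of Kong, Kotani and Zhang \cite{KKZ} is the closest. They show that finiteness of all the exponential moments in \eqref{T}, for the half-line spectral measures, together with a high order expansion of the Weyl functions, suffices for a global classical solution. We know of no earlier necessary and sufficient condition.

Uniqueness is known in $C_tL^2(\R)$ \cite{Zhou}, for bounded solutions \cite{CKV}, and for Green solutions in $C_tH^{-1}(\R)$ \cite{Ouyang}. Quastel and Rodriguez \cite{QR} prove it, for KP-II and hence for KdV, in classes with exponential decay on the right and growth bounds on the left. Each of these results assumes a global bound on the solution. Theorem \ref{unique} assumes only that the \emph{initial} operator is in the limit point case at both ends. Cohen and Kappeler \cite{CK} found nonuniqueness on proper subdomains of the half-plane. Example \ref{nonunique} gives two smooth solutions on the whole half-plane with the same data, so the limit point assumption cannot be dropped.

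Several ideas are borrowed. Splitting off the right tail, so that the rest of the scattering data is analytic, is due to Rybkin \cite{Ryb11}, and \eqref{formula} is a form of his continuous binary Darboux transformation \cite{Ryb22}. The diagonal Green's function is used as an unknown in \cite{KV,KMV,CKV}. The locality of spectral data in Section \ref{weyl} is in the spirit of \cite{Mar,GS}. The last step of the uniqueness proof follows Bennewitz's proof of the Borg--Marchenko theorem \cite{Ben}. Our model for replacing growth conditions by positivity is Widder's theorem on the heat equation \cite{Widder}.

Section \ref{weyl} contains the spectral theory we need, and Section \ref{lax} treats the Lax pair at low regularity. In Section \ref{uniq} we prove uniqueness and the upper bound for the lifespan. Section \ref{ist} is devoted to the operator $\KK$. The main theorem is stated and proved in Section \ref{results}.

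\section{Weyl solutions and the spectral measure}\label{weyl}

Primes denote $x$-derivatives. We write $z=k^2$ with $\im k>0$, and $\lambda=-\kappa^2$ for negative $\lambda$.

We use the following facts from \cite{SS,EGNT}. Let $q=Q'$ with real $Q\in L^2_{\loc}$, and put $D\psi=\psi'-Q\psi$. Then $\LL_q\psi=z\psi$ is a first order system for $(\psi,D\psi)$ with locally integrable coefficients. Let $\theta,\varphi$ be the solutions with $\theta=D\varphi=1$ and $D\theta=\varphi=0$ at a given point. As elements of $H^1_{\loc}$ they are entire in $z$, are $O(e^{C|k|})$ on bounded intervals, and depend continuously on $Q\in L^2_{\loc}$.

Titchmarsh--Weyl theory holds in its usual form. A selfadjoint realization with separated boundary conditions has Weyl solutions $\psi_\pm$ and diagonal Green's function
\[
G(x,z)=\frac{\psi_+\psi_-}{W(\psi_+,\psi_-)}=-\frac1{m_++m_-},\qquad m_\pm=\pm\frac{D\psi_\pm(x)}{\psi_\pm(x)},
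\]
where $W(f,g)=fg'-f'g$. If $q_n\to q$ in $H^{-1}_{\loc}$ and $\LL_q$ is limit point at both ends, then $G_n(x,\cdot)\to G(x,\cdot)$ locally uniformly in $\C^+$ \cite[Theorem 2.1]{GRR}.

\begin{lemma}\label{riccati}
Let $w\in H^{-1}(\R)$ be real and $\delta\in(0,1)$. There is $K\lesssim_\delta1+\|w\|_{H^{-1}}^2$ such that $\LL_w\ge-K^2$ and, for $\im k\ge\delta|k|$ and $|k|\ge K$, the Weyl solutions of $\LL_w$ are
\[
f_\pm=\exp\Big(\pm ikx+\int_0^x\eta_\pm\Big),\qquad
\|\eta_\pm\|_2\lesssim_\delta\big\|(|\xi|+|k|)^{-1}\widehat w\big\|_2 .
\]
The functions $\eta_\pm\in L^2(\R)$ are analytic in $k$ and real for imaginary $k$.
\end{lemma}

\begin{proof}
We must solve $\eta=(\partial_x\pm2ik)^{-1}(w-\eta^2)$. We have $|\xi\pm2k|\gtrsim|\xi|+|k|$, and $(\partial_x\pm2ik)^{-1}$ maps $L^1$ to $L^2$ with norm $(4\im k)^{-1/2}$. So the contraction principle applies in a ball of $L^2$. The resulting $f_\pm$ decay exponentially at $\pm\infty$. They are positive for $k=iK$, whence $\LL_w\ge-K^2$.
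\end{proof}

In particular $\|\eta_\pm\|_2\to0$ as $k\to\infty$, uniformly for $w$ in a compact subset of $H^{-1}$. Also $\|\eta_\pm\|_2\lesssim\|w\|_2/|k|$.

For a solution $\psi$ with $z\in\C^+$ put $j[\psi]=\im(\psi'\overline\psi)$, so that $j'=-\im z\,|\psi|^2$. We call nontrivial solutions $\psi_\pm$ an \emph{$A$-Weyl pair} if $\pm j[\psi_\pm](\pm A)\ge0$. The Weyl solutions of any realization on an interval containing $[-A,A]$ form such a pair. Conversely, if $\psi_\pm$ is an $A$-Weyl pair for every $A$, then $\psi_\pm$ is square integrable at $\pm\infty$.

\begin{lemma}\label{pairs}
Let $q$ range over a compact subset of $H^{-1}_{\loc}$ and let $A\ge5$. Let $f_\pm,\eta_\pm$ correspond to $w=\zeta q$, where $\zeta\in C_0^\infty$ equals one on $[-A-1,A+1]$. As $k\to\infty$ along a ray with $0<\arg k<\pi/2$, the following hold uniformly over all $A$-Weyl pairs and $|x|\le1$:
\begin{gather}
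\frac{\psi_+\psi_-}{W(\psi_+,\psi_-)}=\frac{f_+f_-}{W(f_+,f_-)}+O\big(e^{-(A-3)\im k}\big)=\frac i{2k}(1+o(1)),\label{Gclose}\\
\psi_\pm'/\psi_\pm=\pm ik+\eta_\pm+O\big(e^{-\im k}\big).\label{etaclose}
\end{gather}
\end{lemma}

\begin{proof}
On $[-A,A]$ we have $f_\pm=e^{\pm ikx}(1+o(1))$. Averaging the Wronskian over $[0,1]$ gives $W(f_+,f_-)=-2ik(1+o(1))$. Write $\psi_+=\alpha f_++\beta f_-$. Since $j[\psi_+]$ decreases and is nonnegative at $A$,
\[
\im z\int_{A-1}^A|\psi_+|^2\le\int_0^1j[\psi_+]\le\|\psi_+\|^2_{H^1(0,1)}\lesssim|k|^2\big(|\alpha|+|\beta|e^{\im k}\big)^2 .
\]
As $\im z\gtrsim|k|^2$, this forces $|\beta|\lesssim|\alpha|e^{-(A-1)\im k}$. The same argument applies to $\psi_-$. Both claims follow by substitution; for the second use $\psi_+'/\psi_+-f_+'/f_+=\beta W(f_+,f_-)/(f_+\psi_+)$.
\end{proof}

By \eqref{Gclose}, $G(x,iy)=O(y^{-1/2})$. The Herglotz representation therefore takes the form \cite{KK}
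\begin{equation}\label{herg}
G(x,z)=\int\frac{d\sigma_x(\lambda)}{\lambda-z},\qquad\int\frac{d\sigma_x(\lambda)}{1+|\lambda|}<\infty .
\end{equation}
For $\LL_q$ itself, $\sigma_0$ is the measure $\sigma$ of \eqref{T}. Evaluating \eqref{Gclose} at one large $iy$ gives
\begin{equation}\label{unif}
\int\frac{d\sigma_x(\lambda)}{1+\lambda^2}\le C,\qquad|x|\le1 .
\end{equation}
The constant is the same for all $q$ in a compact subset of $H^{-1}_{\loc}$ and all realizations on intervals containing $[-5,5]$. Both statements persist for locally uniform limits of such Green's functions.

A \emph{truncation of size $A\ge5$} is a realization, bounded from below, on an interval containing $[-A,A]$. Let $\mathcal P$ be the class of functions
\[
F(\lambda)=\int f(\tau)\cos(\tau\sqrt\lambda)\,d\tau,\qquad f\in C_0^\infty(\R)\text{ real and even}.
\]
We say that $F$ has type $S$ if $\operatorname{supp}f\subset[-S,S]$. Then $\lambda F\in\mathcal P$ has type $S$ too, and $|F(k^2)|\lesssim_N(1+|k|)^{-N}e^{S|\im k|}$ for all $N$.

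\begin{lemma}\label{local}
Let $F\in\mathcal P$ have type $S$, and let $h>1$.
\begin{enumerate}
\item Let $g$ be analytic and polynomially bounded in $\im k\ge h$. If $g=O(e^{-B\im k})$ on the ray $\arg k=\pi/4$ with $B>S$, then $\int_{\R+ih}F(k^2)g(k)k\,dk=0$.
\item For a truncation with spectrum in $[-(h-1)^2,\infty)$, we have $|G(x,k^2)|\lesssim|k|^2G(x,-h^2)$ in $\im k\ge h$, and
\[
\int F\,d\sigma_x=\frac1{2\pi i}\int_{\R+ih}F(k^2)G(x,k^2)\,2k\,dk .
\]
\item For $|x|\le1$, the number $p_F(x):=\int F\,d\sigma_x$ is the same for all truncations of size $A>S+3$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ray cuts the half-plane into two sectors of opening less than $\pi$. By the Phragm\'en--Lindel\"of principle, $ge^{-iBk}$ is polynomially bounded in both. Moving the contour upward proves (1). The bound in (2) follows from $|\lambda-k^2|\ge1$ on the spectrum. The formula follows from the identity
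\[
F(\lambda)=\frac1{2\pi i}\int_{\R+ih}\frac{F(k^2)\,2k\,dk}{\lambda-k^2},
\]
which is the residue theorem in the strip $|\im k|<h$. Now (3) follows from (1), (2) and \eqref{Gclose}.
\end{proof}

Fix $F_0\in\mathcal P$ of type $1$ with $f\ge0$ and $\int f=1$. Put
\[
F_s(\lambda)=F_0(\lambda)\cos(s\sqrt\lambda),\qquad p_s=p_{F_s}\qquad(s\ge0).
\]
Then $F_s$ has type $s+1$, and $\cosh s\kappa\le F_s(-\kappa^2)\le e^{(s+1)\kappa}$. By \eqref{unif}, every sufficiently large truncation satisfies
\begin{equation}\label{cosh}
\int_{\lambda<0}\cosh(s\kappa)\,d\sigma_x\le p_s(x)+C ,
\end{equation}
with $C$ independent of $s$. In particular $p_s\ge-C$.

\begin{lemma}\label{determ}
\begin{enumerate}
\item Let $\nu$ be a complex Radon measure with
\[
\int_{\lambda\ge0}(1+\lambda)^{-3}d|\nu|+\int_{\lambda<0}e^{\varepsilon|\lambda|}d|\nu|<\infty
\]
for some $\varepsilon>0$. If $\int F\,d\nu=0$ for all $F\in\mathcal P$, then $\nu=0$.
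\item Suppose that $P:=\int_0^\infty e^{-s^2}|p_s(x)|\,ds<\infty$ for some $|x|\le1$. Then $\LL_q$ is limit point at both ends. Its measure $\sigma_x$ satisfies \eqref{cosh}, $\int F\,d\sigma_x=p_F(x)$ for all $F\in\mathcal P$, and $\int_{\lambda<0}e^{|\lambda|/4}d\sigma_x\lesssim1+P$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take for $f$ smooth cutoffs of $e^{-\tau^2/4s}$. Dominated convergence gives $\int e^{-s\lambda}d\nu=0$ for $0<s<\varepsilon$. By analyticity in $s$, the Fourier transform of $e^{-\varepsilon\lambda/2}\nu$ vanishes.

(2) Take problems on $[-A_n,A_n]$, $A_n\to\infty$, with any separated boundary conditions. Along a subsequence their Green's functions converge, and their measures converge vaguely. By \eqref{unif} and \eqref{cosh}, each $F\in\mathcal P$ is uniformly integrable. Hence the limit measure satisfies \eqref{cosh} and integrates $F$ to $p_F(x)$. Integrating \eqref{cosh} against $e^{-s^2}ds$ gives the Gaussian bound. By (1), the limit of $G=-1/(m_++m_-)$ is the same for all such sequences. If one end were limit circle, we could change the limit of the corresponding $m$-function while keeping the other. So both ends are limit point, and the limit measure is that of $\LL_q$.
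\end{proof}

Now let $q\in X$ be limit point at $-\infty$, and let $x<y$. Let $G^x$ be the Green's function of the Dirichlet operator on $(x,\infty)$, and put $\omega=\psi_+(y)/\psi_+(x)$. Expanding $\psi_-$ in $\psi_+$ and the solution vanishing at $x$, we get
\begin{equation}\label{krein}
G(y,z)=\omega(z)^2G(x,z)+G^x(y,z).
\end{equation}
Apply Lemma \ref{riccati} to $\chi q$, with $\chi=1$ near $[x,\infty)$. It shows that $\omega$ and $G^x$ are analytic and real on $(-\infty,-K^2)$. By Stieltjes inversion,
\begin{equation}\label{base}
d\sigma_y=\omega^2d\sigma_x\ \text{ on }(-\infty,-K^2),\qquad\log\omega(-\kappa^2)=O(\kappa).
\end{equation}
The constants depend only on $x$, $y$ and $\|\chi q\|_{H^{-1}}$. Thus the choice of the origin in \eqref{T} does not affect $T(q)$.

For any $q\in X$, let $\sigma^A$ be the measure at $x=0$ of the Dirichlet operator $\LL^A$ on $(-A,\infty)$. This operator is a truncation. Put
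\[
h_q(s)=\sup_{A\ge5}\int e^{-s\lambda}d\sigma^A(\lambda),
\]
the supremum of the Dirichlet heat kernels at the origin. We write $M_t(\sigma^A)$ for the integral in \eqref{T} with $\sigma^A$ in place of $\sigma$.

\begin{theorem}[Heat kernel formula]\label{heat}
For $q\in X$,
\begin{equation}\label{Theat}
T(q)^{-2}=432\,\limsup_{s\to\infty}s^{-3}\log h_q(s).
\end{equation}
If $0<t<T(q)$, there are real $q_n\in C_0^\infty(\R)$ with $q_n\to q$ in $X$ and $\sup_nM_t(q_n)<\infty$.
\end{theorem}

\begin{proof}
\emph{Step 1.} We show that if $T(q)>0$, then $h_q(s)\le\int e^{-s\lambda}d\sigma$. Use \eqref{krein} with $x=-A$, $y=0$, and put $\tau=\sigma_{-A}$. For $z<-K^2$, the function $\psi=\psi_+/\psi_+(-A)$ is positive and the resolvent of $\LL^A$ has a positive kernel. Hence $\partial_z^n\psi=n!(\LL^A-z)^{-n}\psi\ge0$. All derivatives of $\omega^2$ are therefore nonnegative, and Bernstein's theorem gives $\omega(z)^2=\int_{[0,\infty)}e^{sz}d\Lambda(s)$ with $\Lambda\ge0$.

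Fix $N>K^2$. By \eqref{krein} and \eqref{base},
\[
\int_{\lambda\ge-N}\frac{d\sigma}{\lambda-z}-\int\frac{d\sigma^A}{\lambda-z}
=\omega(z)^2\int_{\lambda\ge-N}\frac{d\tau}{\lambda-z}-\int_{\lambda<-N}\frac{\omega(z)^2-\omega(\lambda)^2}{z-\lambda}\,d\tau ,
\]
first for nonreal $z$ and then for $z<-N$. Each term is a Laplace transform $\int_0^\infty e^{sz}(\cdots)\,ds$. The first term on the right has a nonnegative density. The last integral has the density
\[
\int_{\lambda<-N}\int_{s'>s}e^{(s'-s)\lambda}d\Lambda(s')\,d\tau(\lambda)\le\int_{\lambda<-N}e^{-s\lambda}d\sigma .
\]
Comparing densities gives $\int e^{-s\lambda}d\sigma^A\le\int e^{-s\lambda}d\sigma$ for a.e.\ $s$, and by continuity for all $s>0$.

\emph{Step 2.} Since $s\kappa^2-8t\kappa^3\le s^3/(432t^2)$, Step 1 shows that for $t<T(q)$
\begin{equation}\label{hbound}
h_q(s)\le Me^{s^3/(432t^2)},\qquad s\ge1,
\end{equation}
with some $M$. Conversely, assume \eqref{hbound}. Chebyshev's inequality with $s=12t\kappa$ gives $\sigma^A((-\infty,-\kappa^2])\le Me^{-8t\kappa^3}$ for large $\kappa$. Hence
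\begin{equation}\label{MA}
\sup_AM_{t'}(\sigma^A)<\infty\qquad(t'<t).
\end{equation}
It follows that $p_s(0)\le Ce^{Cs^{3/2}}$, so $\LL_q$ is limit point by Lemma \ref{determ}. Then $\sigma^A\to\sigma$ vaguely, and $T(q)\ge t$. The upper limit in \eqref{Theat} is nonnegative, so this proves \eqref{Theat}. It also proves \eqref{MA} for every $t'<T(q)$.

\emph{Step 3.} Fix $A$ and put $w_N=\chi q+N\beta$. Here $\chi=1$ on $[-A-1,\infty)$, and $\beta\ge0$ is smooth and positive exactly on $(-A-1,-A)$. The operators $\LL_{w_N}$ have a common lower bound. By monotone convergence of forms, their Green's functions at the origin converge to that of $\LL^A$ as $N\to\infty$. Their measures thus converge vaguely and have supports bounded below uniformly. Hence $M_t(w_N)\le M_t(\sigma^A)+1$ for some $N$. For the same reason there is $q_A\in C_0^\infty$ with $\|q_A-w_N\|_{H^{-1}}\le1/A$ and $M_t(q_A)\le M_t(\sigma^A)+2$. Since $w_N=q$ on $(-A,\infty)$, we have $q_A\to q$ in $X$. Now use \eqref{MA}.
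\end{proof}

\section{The Lax pair}\label{lax}

For a compact rectangle $R=I\times J$ put $Y(R)=C(J;H^{-1}(I))\cap L^2(R)$.

\begin{definition}[Solution]\label{defsol}
A \emph{Lax function} of a real $u\in Y(R)$ at energy $z$ is a function $\psi\in C(J;H^1(I))$ that satisfies
\begin{equation}\label{Lax}
-\psi''+u\psi=z\psi,\qquad\partial_t\psi+\psi'''=3(u+z)\psi'
\end{equation}
in distributions. We call $u$ a \emph{solution} on $R$ if it satisfies the KdV equation in distributions and, for every $z$, every solution of the first equation at the initial time extends to a Lax function. A solution on $\R\times[0,T)$ is a solution on every compact subrectangle.
\end{definition}

For smooth $u$, the second equation is the familiar $\partial_t\psi=(2u+4z)\psi'-u'\psi$.

\begin{lemma}\label{stab}
\begin{enumerate}
\item A Lax function is determined by its value at one time. If $u$ is a solution and that value is analytic in $z$, then so is $\psi(\cdot,t)$ for each $t$.
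\item Let solutions $u_n$ converge to $u$ in $Y(R)$. Then $u$ is a solution. If $z_n\to z$, and Lax functions $\psi_n$ of $u_n$ at energy $z_n$ converge in $H^1(I)$ at one time, then they converge in $C(J;H^1(I))$ to a Lax function of $u$.
\item A distributional solution on $\R\times[0,T)$ that lies locally in $C_tH^{-1}_x\cap L^2_tL^4_x$ is a solution.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $t_1$ and $z_1$, choose $\phi_1,\phi_2\in C_0^\infty(I)$ so that $c_j=\int\phi_j\psi$ are coordinates on the solution space of $\LL_{u(t_1)}\psi=z_1\psi$. They remain coordinates for nearby potentials and energies. Testing the second equation in \eqref{Lax} gives
\begin{equation}\label{ode}
\dot c_j=\int\big(\phi_j'''\psi+3\phi_j(u+z)\psi'\big)dx .
\end{equation}
This is a linear system for $(c_1,c_2)$. Its matrix is $O(1+\|u(t)\|_2)$, is analytic in $z$, and depends continuously in $L^1_t$ on $(u,z)\in Y(R)\times\C$. Covering $J$ by finitely many short intervals, we obtain (1) and the convergence in (2). The equations pass to the limit because $u_n^2$ and $u_n\psi_n'$ converge in $L^1(R)$.

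For (3), let $u_\varepsilon$ be a mollification of $u$ in $x$. Its KdV residual $r_\varepsilon=3((u^2)_\varepsilon-u_\varepsilon^2)'$ tends to zero in $L^1_tH^{-1}(I)$. Let $\psi_\varepsilon$ solve the first equation for $u_\varepsilon$, with coordinates evolving by \eqref{ode}. Put $\xi_\varepsilon=\partial_t\psi_\varepsilon+\psi_\varepsilon'''-3(u_\varepsilon+z)\psi_\varepsilon'$. Then $\int\phi_j\xi_\varepsilon=0$, and the Lax identity gives $(\LL_{u_\varepsilon}-z)\xi_\varepsilon=-r_\varepsilon\psi_\varepsilon$. The map $\xi\mapsto((\LL_{u_\varepsilon}-z)\xi,\int\phi_1\xi,\int\phi_2\xi)$ from $H^1(I)$ to $H^{-1}(I)\times\C^2$ has a uniformly bounded inverse. So $\xi_\varepsilon\to0$ in $L^1_tH^1(I)$, and $\psi_\varepsilon$ converges to a Lax function.
\end{proof}

By (3), classical solutions and locally bounded, weakly continuous weak solutions are solutions in our sense. By (2), so are the solutions in the next theorem.

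\begin{theorem}[Killip--Vi\c{s}an {\cite[Theorems 1.1, 1.2]{KV}}]\label{KVthm}
The KdV flow on real Schwartz functions extends to a jointly continuous flow on $H^{-1}(\R)$ with bounded orbits. If the data converge in $H^{-1}(\R)$, then the orbits converge in $L^2_{\loc}(\R^2)$.
\end{theorem}

\begin{lemma}\label{ident}
Let $\psi_1,\psi_2,\psi$ be Lax functions on $R$ at energy $z$. Then $W(\psi_1,\psi_2)$ is constant, and $p=\psi_1\psi_2$ satisfies
\begin{equation}\label{law}
\partial_tp=(2p''-6up+12zp)' .
\end{equation}
Suppose that $\psi$ has no zeros, $k^2=z$ (with either sign of $k$), $|k|\ge1$, and put $\eta=\psi'/\psi-ik$. Then $\psi=c\exp(ikx+4ik^3t+E)$ with a constant $c$ and
\begin{equation}\label{E}
\sup_R|E|\lesssim\sup_J\|\eta\|_2+\int_J\big(\|u\|_2\|\eta\|_2+|k|\,\|\eta\|_2^2\big)dt .
\end{equation}
The norms are taken over $I$, and the implied constant depends only on $I$ and an upper bound for $|J|$.
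\end{lemma}

\begin{proof}
By \eqref{Lax}, $\psi\in L^2_tH^2_x$ and $\partial_t\psi\in L^2_tH^{-1}_x$. This justifies the product and chain rules for $\psi_1\psi_2$, $\psi_1\psi_2'$ and $\log\psi$ against test functions. The calculations below then take place at a fixed time with $u(t)\in L^2(I)$, and by continuity we may take $u(t)$ smooth.

The operator $(2u+4z)\partial_x-u'$ acts on $(\psi,\psi')$ by a traceless matrix, so $W$ is constant. From $(\psi_1'\psi_2')'=(u-z)p'$ we get $\partial_tp=-p'''+6up'$. Together with $p'''=2(up)'+2up'-4zp'$ this gives \eqref{law}. Finally, $u=\eta'+2ik\eta+\eta^2$ yields
\[
\partial_t\log\psi=4ik^3-\eta''-(\eta^2)'+2u\eta+2ik\eta^2 .
\]
Average this against a fixed bump function in $x$, and use $\partial_x\log\psi=ik+\eta$.
\end{proof}

\begin{lemma}\label{short}
Let $u$ be a solution on $\R\times[0,T)$, and let $T'<T$.
\begin{enumerate}
\item The Lax functions with initial values $\theta,\varphi$ are $O(e^{C|k|^3})$, locally uniformly in $(x,t)$.
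\item Fix $A\ge5$. For large $\rho$ and every $t_0\le T'$, there are Lax functions at $z=i\rho^2$ that form an $A$-Weyl pair for all $t\in[t_0,t_0+\rho^{-3}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $u^\rho(y,\tau)=\rho^{-2}u(x_0+y/\rho,t_0+\tau/\rho^3)$ on $R_0=[-1,1]\times[0,1]$. This is a solution, and its Lax functions at energy $z/\rho^2$ are the rescaled Lax functions of $u$. Its $C_\tau H^{-1}_y$ norm is $O(\rho^{-1/2})$. Its $L^2(R_0)$ norm equals that of $u$ on a shrinking rectangle. So $u^\rho\to0$ in $Y(R_0)$, uniformly for $t_0\le T'$ and bounded $x_0$.

By Lemma \ref{stab}(2) and compactness, for $|z|\le\rho^2$ the $H^1(-1,1)$ norm of a rescaled Lax function grows by at most a fixed factor over $0\le\tau\le1$. Iterating $O(\rho^3)$ times proves (1).

For (2), start at time $t_0$ from the solutions $f_\pm$ of Lemma \ref{pairs} for $u(t_0)$. Rescaled about $x_0=A$ and normalized there, $f_+$ tends to $e^{ik_0y}$ in $H^1(-1,1)$, where $k_0=e^{i\pi/4}$. By Lemma \ref{stab}(2), the rescaled Lax function tends to $e^{ik_0y+4ik_0^3\tau}$. So $\int_0^1j\,dy>0$ for large $\rho$ and all $\tau\in[0,1]$. Since $j$ decreases in $y$, it is positive at $y=0$. The argument at $-A$ is the same.
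\end{proof}

We write $p_F(x,t)$ for the function $p_F$ of the potential $u(t)$. For $\phi\in C_0^\infty((-1,1)\times(0,T))$ put
\[
\mathcal D_z\phi=\partial_t\phi-2\phi'''+6u\phi'-12z\phi',
\]
so that \eqref{law} reads $\iint p\,\mathcal D_z\phi=0$.

\begin{theorem}\label{moments}
Let $u$ be a solution on $\R\times[0,T)$ and let $F\in\mathcal P$. Then $p_F$ is continuous on $[-1,1]\times[0,T)$ and
\begin{equation}\label{lawF}
\partial_tp_F=(2p_F''-6up_F+12p_{\lambda F})' .
\end{equation}
Moreover, if for a.e.\ $t$ the measurable function $G(x,t,z)$ is formed from an $A$-Weyl pair of $u(t)$, then
\begin{equation}\label{eps}
\epsilon(z):=\iint G\,\mathcal D_z\phi\,dx\,dt=O\big(|k|^3e^{-(A-3)\im k}\big)\quad\text{for }\arg k=\pi/4 .
\end{equation}
\end{theorem}

\begin{proof}
Let $z=i\rho^2$. Take a partition of unity $\vartheta_l(t)$ with bounded overlap, supports of length $\rho^{-3}$, and $|\dot\vartheta_l|\lesssim\rho^3$. On the support of $\vartheta_l$, let $G_l=\psi_+\psi_-/W$ be formed from the pair in Lemma \ref{short}(2). By Lemma \ref{ident}, $G_l$ solves \eqref{law}. Hence
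\[
\epsilon(z)=\sum_l\iint(G-G_l)\,\mathcal D_z(\vartheta_l\phi),
\]
and \eqref{eps} follows from \eqref{Gclose}.

Now let $G$ belong to the Dirichlet problem on $[-A,A]$, where $A-3$ exceeds the type of $F$. These problems have a common lower bound on compact time intervals, and $G$ is continuous in $(x,t)$. So $p_F$ is continuous by Lemma \ref{local}(2). By the same lemma, applied to $F$ and $\lambda F$, equation \eqref{lawF} tested with $\phi$ says that $\int_{\R+ih}F(k^2)\epsilon(k^2)k\,dk=0$. This holds by Lemma \ref{local}(1) and \eqref{eps}.
\end{proof}

\section{Uniqueness and the obstruction to existence}\label{uniq}

In this section $u$ is an arbitrary solution on $\R\times[0,T)$. The next estimate expresses the fact that deep bound states near the origin would travel too fast to be compatible with local regularity. Its proof rests on the positivity of the spectral measure.

\begin{lemma}\label{widder}
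For each compact $J\subset(0,T)$ there is $C$ such that
\begin{equation}\label{W1}
\int_J\sup_{|x|\le1/2}p_S(x,t)\,dt\le Ce^{CS^{3/2}},\qquad S\ge1 .
\end{equation}
If $u(0)\in X$, then also $p_S(0,0)\le Ce^{CS^{3/2}}$.
\end{lemma}

\begin{proof}
Fix $T'<T$ with $J\subset(0,T')$. Let $s:[0,T']\to[0,S]$ be Lipschitz with $|\dot s|\lesssim S$. Put $\phi_0=(1-x^2)_+^5$ and
\[
V(t)=\int\phi_0'(x)\,p_{s(t)}(x,t)\,dx .
\]
Let $\lambda_n,e_n$ be the eigenvalues and real normalized eigenfunctions of the Dirichlet problem for $u(t)$ on $[-A,A]$, where $A>S+4$. By \eqref{lawF}, $V$ is absolutely continuous and
\begin{gather*}
\dot V=\sum_n\Big(F_s(\lambda_n)\,\mathcal I_n+\dot s\,\partial_sF_s(\lambda_n)\int\phi_0'e_n^2\Big),\\
\mathcal I_n=\int\big(-2\phi_0''''-12\lambda_n\phi_0''+6u\phi_0''\big)e_n^2\,dx .
\end{gather*}

Consider a term with $\lambda_n=-\kappa^2$ and $\kappa$ large. Apply Lemma \ref{riccati} to $\zeta u(t)$, where $\zeta$ is a fixed cutoff equal to one on $[-2,2]$. On $[-1,1]$ we get
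\[
e_n=\alpha e^{-\kappa x}h_++\beta e^{\kappa x}h_-,
\]
where $h_\pm\to1$ in $H^1(-1,1)$ as $\kappa\to\infty$, uniformly in $t\le T'$. Put $N=\int\phi_0e^{2\kappa x}dx\asymp\kappa^{-6}e^{2\kappa}$. For $l\le4$,
\[
\int\phi_0^{(l)}e^{\pm2\kappa x}=(\mp2\kappa)^lN,\qquad\int|\phi_0^{(l)}|e^{\pm2\kappa x}\lesssim\kappa^lN .
\]
Also $\|\phi_0''e^{\pm2\kappa x}\|_{H^1}\lesssim\kappa^{7/2}N$, which controls the term containing $u$ by the $H^{-1}$ norm of $u(t)$. The cross terms are $O(\kappa^2|\alpha\beta|)$. Since $-2\cdot16+12\cdot4=16$, with $\mathcal E=N(\alpha^2+\beta^2)$ we obtain
\[
\mathcal I_n=(16+o(1))\kappa^4\mathcal E,\qquad\Big|\int\phi_0'e_n^2\Big|\lesssim\kappa\mathcal E,\qquad\sup_{|x|\le1/2}e_n^2\le\mathcal E .
\]
On the negative axis $F_s>0$ and $|\partial_sF_s|\le\kappa F_s$. So the $n$-th term of $\dot V$ is at least $(15\kappa^4-CS\kappa^2)\mathcal EF_s(\lambda_n)$. This exceeds $F_s(\lambda_n)\sup_{|x|\le1/2}e_n^2$ once $\kappa\ge C_1\sqrt S$, with $C_1$ independent of $S$ and $A$.

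For $\lambda\ge-C_1^2S$ we have $(1+|\lambda|)^3(|F_s|+|\partial_sF_s|)\le Ce^{CS^{3/2}}$. So \eqref{unif} controls the remaining terms, both in $\dot V$ and in $p_s$. Altogether,
\begin{equation}\label{Vdot}
\dot V(t)\ge\sup_{|x|\le1/2}p_{s(t)}(x,t)-Ce^{CS^{3/2}}\big(1+\|u(t)\|_{L^2(-1,1)}\big).
\end{equation}
Take $s=S$ on $J$ and $s(0)=s(T')=0$. Then $V(0)$ and $V(T')$ do not depend on $S$. Since $p_s\ge-C$, integrating \eqref{Vdot} proves \eqref{W1}.

Now let $q=u(0)\in X$ and take $s(t)=S(1-t/T')$. Then \eqref{Vdot} gives $V(0)\le Ce^{CS^{3/2}}$. Let $f_\pm$ correspond to $\chi q$, with $\chi=1$ on $[-2,\infty)$. At $t=0$ write $e_n=\alpha f_++\beta f_-$ on $[-1,A]$. The condition $e_n(A)=0$ gives $|\beta/\alpha|\le e^{-2\kappa A+C\sqrt A}\le e^{-\kappa}$ for $\kappa\ge C_2$, with $C_2$ independent of $A$. Enlarging $C_2$, we get $\int\phi_0'e_n^2\ge\kappa N\alpha^2\ge e_n(0)^2$ for these $n$. The other eigenvalues are controlled by \eqref{unif}. Hence $p_S(0,0)\le V(0)+Ce^{C_2S}$.
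\end{proof}

\begin{theorem}[Evolution of Weyl solutions]\label{persist}
For a.e.\ $t$, the operator $\LL_{u(t)}$ is limit point at both ends. Suppose that this also holds at $t=0$. For $z\in\C^+$, let $\psi_\pm$ be the Lax functions that start from the Weyl solutions, with $\psi_\pm(0,0)=1$. Then they form an $A$-Weyl pair for all $A$ and $t$. Along each ray $0<\arg k<\pi/2$,
\begin{equation}\label{asym}
\psi_\pm(x,t,k^2)=e^{\pm(ikx+4ik^3t)}(1+o(1)),\qquad|x|\le1 .
\end{equation}
\end{theorem}

\begin{proof}
By \eqref{W1}, the function $P(t)=\int_0^\infty e^{-s^2}\sup_{|x|\le1/2}|p_s(x,t)|\,ds$ is locally integrable on $(0,T)$. Lemma \ref{determ}(2) now gives the first claim. Let $G(x,t,z)$ and $\sigma_{x,t}$ belong to $\LL_{u(t)}$ at these times. They are measurable in $t$, being limits of the corresponding objects for Dirichlet problems. By Lemma \ref{determ}(2), \eqref{unif} and the Cauchy--Schwarz inequality,
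\[
\int_{\lambda<0}(1+|\lambda|)e^{|\lambda|/10}d\sigma_{x,t}\lesssim(1+P(t))^{1/2},\qquad|x|\le1/2 .
\]
The right side is in $L^2_{\loc}(0,T)$. Let $\phi\in C_0^\infty((-\frac12,\frac12)\times(0,T))$. Since $u\in L^2_{\loc}$, the measure
\[
d\nu(\lambda)=\iint\mathcal D_\lambda\phi\;d\sigma_{x,t}(\lambda)\,dx\,dt
\]
satisfies the growth condition of Lemma \ref{determ}(1). By \eqref{lawF} it annihilates $\mathcal P$, so $\nu=0$. The function $\epsilon$ of \eqref{eps} satisfies $\partial_z^2\epsilon=2\int(\lambda-z)^{-3}d\nu=0$, and it tends to zero along the imaginary axis. Hence $\epsilon=0$. In other words, $G$ solves \eqref{law} for $|x|<1/2$.

Fix $z\in\C^+$. Let $\pi_1,\pi_2,\pi_3$ be the three products formed from a basis of Lax functions, and write $G=\sum_lc_l(t)\pi_l$. Near a given time choose three test functions $\phi_i(x)$ so that the matrix $\Pi=(\int\phi_i\pi_l)$ is invertible. Both $G$ and the $\pi_l$ solve \eqref{law}. Hence $\Pi$ is absolutely continuous and $\partial_t(\Pi c)=\dot\Pi c$, so $c$ is constant.

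It follows that there are Lax functions with $G=\widetilde\psi_+\widetilde\psi_-/W(\widetilde\psi_+,\widetilde\psi_-)$ for a.e.\ $t$. Such a factorization is unique up to constant multiples, because interchanging the factors changes the sign. So $\widetilde\psi_\pm$ are the Weyl solutions for a.e.\ $t$. By continuity they form an $A$-Weyl pair for all $A$ and $t$. At $t=0$ they are therefore multiples of $\psi_\pm$.

Finally, apply \eqref{etaclose} with $A=5$. For $\eta=\psi_\pm'/\psi_\pm\mp ik$ on $[-1,1]$ it gives $\|\eta\|_2\to0$ locally uniformly in $t$, and $|k|\,\|\eta\|_2\lesssim1+\|\zeta u(t)\|_2$. So the right side of \eqref{E} tends to zero, which is \eqref{asym}.
\end{proof}

\begin{theorem}[Uniqueness]\label{unique}
Let $q\in H^{-1}_{\loc}(\R)$ be real, with $\LL_q$ limit point at both ends. Then \eqref{KdV} has at most one solution on $\R\times[0,T)$.
\end{theorem}

\begin{proof}
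Let $u_1,u_2$ be two solutions. Let $\theta_l,\varphi_l,\psi_{\pm,l}$ be the Lax functions of $u_l$ with the common initial values $\theta,\varphi,\psi_\pm$, all normalized at the origin. Fix $t$ and $|x|\le1$, and put
\[
\Delta(z)=\theta_1\varphi_2-\varphi_1\theta_2=\frac{\psi_{+,1}\psi_{-,2}-\psi_{-,1}\psi_{+,2}}{W(\psi_+,\psi_-)} .
\]
By Lemmas \ref{stab} and \ref{short}, $\Delta$ is a real entire function of order at most $3/2$. We have $1/W=G(0,0,z)=O(1/k)$ on nonreal rays. So by \eqref{asym} and symmetry, $\Delta\to0$ along the rays $\arg z=\pm\pi/4,\pm3\pi/4$. These bound sectors of opening $\pi/2<2\pi/3$. The Phragm\'en--Lindel\"of and Liouville theorems give $\Delta\equiv0$.

Thus $\psi_{+,1}/\psi_{-,1}=\psi_{+,2}/\psi_{-,2}$ on $[-1,1]$. Differentiating in $x$ and using the equality of the Wronskians, we get $\psi_{-,1}^2=\psi_{-,2}^2$. Hence $u_1(t)=u_2(t)$ on $(-1,1)$. By translation the same holds on $\R$.
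\end{proof}

\begin{theorem}\label{necessary}
If $q\in X$ and \eqref{KdV} has a solution on $\R\times[0,T)$, then $\LL_q$ is limit point at both ends and $T\le T(q)$.
\end{theorem}

\begin{proof}
The first claim follows from the second part of Lemma \ref{widder} and Lemma \ref{determ}(2). So Theorem \ref{persist} applies. We have $\psi_+=\theta+m_+\varphi$, where $m_+$ is a Herglotz function analytic off some half-line $[-K^2,\infty)$. For large $k$ in the sector $|\arg k-\pi/2|\le\pi/12$, the function $\psi_+(0,t,k^2)e^{-4ik^3t}$ is therefore analytic and $O(e^{C|k|^3})$. It tends to $1$ on both sides of the sector, by \eqref{asym} and symmetry. By Phragm\'en--Lindel\"of it tends to $1$ inside as well. Thus
\[
\psi_+(0,t,-\kappa^2)=e^{4\kappa^3t}(1+o(1)).
\]
For a.e.\ $t$ the $\psi_\pm$ are the Weyl solutions of $u(t)$. Expanding $\psi_-$ in $\psi_+$ and $\varphi$ gives
\[
G(0,t,z)=\psi_+(0,t,z)^2\,G(0,0,z)+\psi_+(0,t,z)\,\varphi(0,t,z).
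\]
Stieltjes inversion yields $d\sigma_{0,t}=\psi_+(0,t,\lambda)^2d\sigma$ on $(-\infty,-K^2)$. By \eqref{herg}, $\int_{\lambda<0}(1+|\lambda|)^{-1}e^{8t\kappa^3}d\sigma<\infty$ for a.e.\ $t<T$.
\end{proof}

\section{The IST operator}\label{ist}

Let $q\in X$ and $0<T'<T''<T(q)$. Fix $a\in\R$ and a cutoff $\chi$ as in Hypothesis \ref{hyp} with $\chi=1$ on $[a-1,\infty)$. Let $v$ be the solution of Theorem \ref{KVthm} with data $\chi q$. Let $G^0$ and $\sigma^0_a$ belong to $\LL_{\chi q}$. Choose $K\ge1$ so that Lemma \ref{riccati} applies with $\delta=1/2$ to every $v(t)$.

For $|k|\ge K$ and $\im k\ge|k|/2$, let $\psi(x,t,z)$ be the Lax function of $v$ that starts from the right Weyl solution, with $\psi(a,0,z)=1$. By Theorem \ref{persist}, conjugation and analyticity in $z$, it is the right Weyl solution of $v(t)$ for every $t\ge0$. Use \eqref{E} on $[a,a+1]\times[0,t]$ with $\|\eta\|_2\lesssim1$, and then Lemma \ref{riccati} in the variable $x$. For $0\le t\le T'$ this gives
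\[
|\psi|\le C\exp\big\{-(x-a)\im k-4t\im k^3+C|k|t+C|x-a|^{1/2}\big\}.
\]
Since $\psi'=(ik+\eta)\psi$, it follows that
\begin{equation}\label{psibound}
\|\psi(\cdot,t,z)\|_{H^1(b,\infty)}\le C_b|k|\exp\big\{-(b-a)\im k-4t\im k^3+C|k|t\big\}.
\end{equation}
For fixed $a$ and $T'$, the constants are uniform when $\chi q$ ranges over a convergent sequence in $H^{-1}(\R)$.

For $\rho\ge K$ take the boundary of $\{|k|\ge\rho,\ \im k\ge|k|/2\}$, oriented from left to right. Let $\Gamma_\rho$ be its image under $z=k^2$. On its infinite parts $\im k^3=|k|^3$, and it meets the real axis only at $-\rho^2$.

\begin{definition}[IST operator]\label{defK}
For real $\lambda$ and any $\rho\ge K$ with $-\rho^2<\lambda$, put
\[
\mathcal F_t(\lambda;y,y')=\frac1{2\pi i}\int_{\Gamma_\rho}\frac{\psi(y,t,z)\psi(y',t,z)}{\lambda-z}\,dz,\qquad
\mathcal K_t=\int\mathcal F_t(\lambda)\,d(\sigma_a-\sigma_a^0)(\lambda).
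\]
The \emph{IST operator} $\KK(x,t)$ is the integral operator on $L^2(x,\infty)$ with kernel $\mathcal K_t$.
\end{definition}

Let $\mathcal B_b$ be the projective tensor product of two copies of $H^1(b,\infty)$. A kernel in $\mathcal B_b$ defines a trace class operator on $L^2(x,\infty)$ for each $x\ge b$. We call a pair $(b,J)$ \emph{admissible} if $J=[0,T']$ and $b\ge a+1$, or if $J$ is a compact subinterval of $(0,T']$ and $b$ is arbitrary.

\begin{theorem}[Properties of the IST operator]\label{propK}
Let $(b,J)$ be admissible.
\begin{enumerate}
\item $\mathcal K_t\in C(J;\mathcal B_b)$. If $q_n\to q$ in $X$ and $\sup_nM_{T''}(q_n)<\infty$, then $\mathcal K_{n,t}\to\mathcal K_t$ in this space.
\item If $q\in C_0^\infty$, then the Schwartz solution of \eqref{KdV} satisfies \eqref{formula} for $x\ge b$, $t\in J$.
\item For $x\ge b$ and $t\in J$, the operator $1+\KK(x,t)$ is selfadjoint, positive and invertible.
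\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $0\le\gamma\le1$ be continuous, equal to $1$ on $[-4K^2,\infty)$ and to $0$ on $(-\infty,-9K^2]$. For $\lambda\ge-9K^2$ compute $\mathcal F_t(\lambda)$ on $\Gamma_{4K}$. For $\lambda\le-4K^2$ move the contour to $\Gamma_K$, picking up the residue $\psi\otimes\psi$ at $\lambda$. This gives
\begin{equation}\label{mu}
\mathcal K_t=\int\psi\otimes\psi\,d\mu,\qquad
\mu=(1-\gamma)\sigma_a+\frac{g_1\,dz|_{\Gamma_{4K}}+g_2\,dz|_{\Gamma_K}}{2\pi i},
\end{equation}
where
\[
g_1(z)=\int\frac{\gamma\,d\sigma_a-d\sigma_a^0}{\lambda-z},\qquad g_2(z)=\int\frac{(1-\gamma)\,d\sigma_a}{\lambda-z}.
\]
By \eqref{herg}, these functions are bounded on their contours. By \eqref{psibound}, $\|\psi\|^2_{H^1(b,\infty)}$ decays exponentially in $|k|$ along the contours, uniformly for $t\in J$. On the negative axis it is $O(e^{8T'\kappa^3+C\kappa})$, which is $\sigma_a$-integrable by \eqref{base}. So the integral converges in $C(J;\mathcal B_b)$. For $t>0$ the same bounds give
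\begin{equation}\label{super}
\int e^{N|k|}\|\psi\|^2_{H^1(b,\infty)}\,d|\mu|<\infty\quad\text{for all }N\text{ and }b .
\end{equation}

Now let $q_n\to q$. By Theorem \ref{KVthm}, we may use the same $K$ and the same constants in \eqref{psibound} for all $n$. By Lemma \ref{stab}(2) and the exponential decay in $x$, $\psi_n\to\psi$ in $H^1(b,\infty)$, uniformly in $t\le T'$ and locally uniformly in $z$.

The Green's functions $G_n(a,z)$ and $G^0_n(a,z)$ converge for nonreal $z$. In particular $\sigma_{a,n}\to\sigma_a$ vaguely. By \eqref{base}, $\int_{\lambda<0}e^{8t\kappa^3}d\sigma_{a,n}$ is bounded in $n$ for each $t<T''$. Hence the part of \eqref{mu} on the negative axis converges, and $g_{2,n}\to g_2$ boundedly on $\Gamma_K$.

Next, $g_{1,n}=G_n-G_n^0-g_{2,n}\to g_1$ at nonreal points. The real parts of $G_n-g_{2,n}$ and $G_n^0$ at $z=-16K^2+i$ are bounded in $n$. They control $\int(1+|\lambda|)^{-1}(\gamma\,d\sigma_{a,n}+d\sigma^0_{a,n})$, so the $g_{1,n}$ are uniformly bounded on $\Gamma_{4K}$. Dominated convergence completes the proof of (1).

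(2) We use the classical inverse scattering transform \cite{Mar,DT,Dyson,Poppe}. For $q\in C_0^\infty$ the right reflection coefficient $R$ is meromorphic in $\C^+$. It is determined by $G(x,k^2)=\frac i{2k}(1+R(k)e^{2ikx})$ for large $x$. For $t>0$ and large $h$, the Marchenko kernel of $u(t)$, bound states included, is
\[
\Omega(s,t)=\frac1{2\pi}\int_{\R+ih}R(k)e^{iks+8ik^3t}dk .
\]
The operator $\HH$ on $L^2(x,\infty)$ with kernel $\Omega(y+y',t)$ is trace class, $1+\HH>0$, and $u=-2\partial_x^2\log\det(1+\HH)$. Let $R_0$ and $\HH_0$ be the same objects for $v$.

Let $1+\mathbb B$ be the upper triangular transformation operator that maps $e^{iky}$ to the right Jost solution $f(y,t,k)$ of $v(t)$. The Marchenko equation says that $(1+\mathbb B)(1+\HH_0)-1$ is lower triangular. Then $(1+\mathbb B)(1+\HH_0)(1+\mathbb B)^*-1$ is a lower triangular selfadjoint integral operator, so it vanishes. Therefore
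\begin{equation}\label{conj}
(1+\mathbb B)(1+\HH)(1+\mathbb B)^*=1+\frac1{2\pi}\int_{\R+ih}(R-R_0)e^{8ik^3t}f\otimes f\,dk .
\end{equation}
The left side is positive, and its determinant is $\det(1+\HH)/\det(1+\HH_0)$.

We have $\psi=e^{4ik^3t}f(y,t,k)/f(a,0,k)$. By \eqref{krein} with $x=a$ and large $y$,
\[
R-R_0=-2ik\,(G-G^0)(a,k^2)/f(a,0,k)^2 .
\]
In $\im k\ge h$, the functions $R$, $R_0$ and $e^{-iky}f$ grow at most exponentially in $\im k$. So the factor $e^{8ik^3t}$ allows us to deform the contour, and the last term of \eqref{conj} becomes
\begin{equation}\label{Ksmooth}
\frac1{2\pi i}\int_{\Gamma_\rho}\psi\otimes\psi\;(G-G^0)(a,z)\,dz,\qquad\rho=2h .
\end{equation}
By \eqref{herg} and Fubini's theorem this is $\KK(x,t)$. This proves (2) and (3) for $t>0$. For $t=0$ and $x\ge a+1$, the operator $\KK(x,0)$ is also given by \eqref{Ksmooth}. Letting $\rho\to\infty$ and using \eqref{psibound}, we get $\KK(x,0)=0$. Since $u=v$ there, (2) and (3) hold in this case too.

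(3) For general $q$, use the sequence from Theorem \ref{heat} together with (1). We find that $\KK(x,0)=0$ for $x\ge a+1$. For $t>0$, we find that $\KK(x,t)$ is selfadjoint and $1+\KK(x,t)\ge0$ for \emph{every} $x$. It remains to exclude a nontrivial kernel.

Let $(1+\KK(x,t))g=0$, and extend $g$ by zero to $(x-1,\infty)$. The nonnegative form of $1+\KK(x-1,t)$ vanishes on $g$, so $(1+\KK(x-1,t))g=0$. By \eqref{mu},
\[
-g(y)=\int\psi(y,t,z)\,d\nu(z)\quad(y>x-1),\qquad d\nu=\Big(\int g\psi\,dy\Big)d\mu .
\]
The left side vanishes on $(x-1,x)$. By \eqref{super} we may apply $\LL_{v(t)}$ repeatedly under the integral. At $y_0=x-\frac12$ this gives
\[
\int z^n\psi(y_0,t,z)\,d\nu=\int z^nD\psi(y_0,t,z)\,d\nu=0,\qquad n\ge0 .
\]
Now $\psi(y)=\psi(y_0)\theta(y,z)+D\psi(y_0)\varphi(y,z)$, with $\theta,\varphi$ normalized at $y_0$. By Cauchy's estimates, their Taylor series in $z$ are dominated by $Ce^{C|k|}$. So \eqref{super} permits termwise integration, and $g=0$.
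\end{proof}

\section{Main results}\label{results}

\begin{theorem}[Main Theorem]\label{main}
Let $q$ satisfy Hypothesis \ref{hyp}, and let $0<T\le\infty$.
\begin{enumerate}
\item The problem \eqref{KdV} has a solution on $\R\times[0,T)$ if and only if $T\le T(q)$. The number $T(q)$ is given by \eqref{T}, or equivalently by \eqref{Theat}.
\item The solution is unique and belongs to $C([0,T);X)$. For all $x\in\R$ and $0<t<T$ the determinant below is positive, and
\[
u(x,t)=v(x,t)-2\partial_x^2\log\det\left(1+\KK(x,t)\right).
\]
\item Let $0<T'<T''<T(q)$. If $q_n\to q$ in $X$ and $\sup_nM_{T''}(q_n)<\infty$, then $u_n\to u$ in $C([0,T'];X)$ and in $L^2_{\loc}(\R\times[0,T'])$. There are such sequences in $C_0^\infty(\R)$.
\item If $q$ vanishes on a right half-line, then for $0<t<T(q)$ the function $u(\cdot,t)$ extends meromorphically to $\C$ and has no real poles.
\end{enumerate}
\end{theorem}

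\begin{proof}
Necessity in (1) and uniqueness follow from Theorems \ref{necessary} and \ref{unique}. We turn to existence.

Consider a real symmetric kernel $\mathcal K\in\mathcal B_b$ for which $1+\KK$ is positive and invertible on $L^2(x,\infty)$ for all $x\ge b$. Put $g_x=\mathcal K(\cdot,x)$ and
\[
r(x)=\mathcal K(x,x)-\langle(1+\KK)^{-1}g_x,g_x\rangle ,
\]
with the inner product of $L^2(x,\infty)$. This is the resolvent kernel $\mathcal R$ of $\KK$ at the point $(x,x)$. The standard identities $\partial_x\log\det(1+\KK)=-r$ and $\partial_x\mathcal R(y,y')=\mathcal R(y,x)\mathcal R(x,y')$ give
\begin{equation}\label{second}
-\partial_x^2\log\det(1+\KK)=\frac d{dx}\mathcal K(x,x)-2\langle(1+\KK)^{-1}g_x,\partial_xg_x\rangle+r^2 .
\end{equation}
The $\mathcal B_b$ norm controls $\mathcal K(x,x)$ in $H^1(b,\infty)$ and $x\mapsto g_x$ in $H^1((b,\infty);L^2)$. Also $(1+\KK)^{-1}$ is bounded uniformly in $x\ge b$. So the right side of \eqref{second} is a continuous function of $\mathcal K$ with values in $L^2(b,\infty)$. In particular the identity extends from smooth kernels to all those considered.

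Let $T'<T''<T(q)$, and take $q_n\in C_0^\infty$ from Theorem \ref{heat} with $t=T''$. By Theorem \ref{propK} and \eqref{second}, for each admissible $(b,J)$,
\begin{equation}\label{conv}
u_n-v_n\to-2\partial_x^2\log\det(1+\KK)\quad\text{in }C(J;L^2(b,\infty)).
\end{equation}
By Theorem \ref{KVthm}, $v_n\to v$ in $C([0,T'];H^{-1}(\R))$ and in $L^2_{\loc}$. Take $b=a+1$ and $J=[0,T']$. Since $a$ is arbitrary and $u_n$ does not depend on it, $u_n$ converges in $C([0,T'];X)$ and in $L^2_{\loc}(\R\times[0,T'])$. By Lemma \ref{stab}(2), the limit $u$ is a solution with $u(0)=q$. By uniqueness, the solutions obtained for different $T'$ agree. This proves (1).

By \eqref{conv}, formula \eqref{formula} holds on all admissible sets, which gives (2). Since the formula is now known for all data with positive lifespan, \eqref{conv} applies to every sequence as in (3). This proves (3).

For (4), choose $a$ and $\chi$ with $\chi q=0$. Then $v=0$ and $\psi=e^{ik(x-a)+4ik^3t}$. After translation to $L^2(0,\infty)$, the operator $\KK(x,t)$ is the Hankel operator with kernel
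\[
\int e^{ik(y+y')}e^{2ik(x-a)+8ik^3t}d\mu .
\]
By \eqref{super} it is an entire function of $x$ in trace norm. Its determinant is therefore entire, and it is positive for real $x$.
\end{proof}

The lifespan is easy to compute in several cases.

\begin{corollary}\label{cor}
Let $q$ satisfy Hypothesis \ref{hyp}.
\begin{enumerate}
\item If the Dirichlet operator on $(-A,\infty)$ is bounded below by $-o(A)$ as $A\to\infty$, then the solution is global.
\item If $q$ is a function, bounded on every right half-line, and $q(x)/x\to c\in[0,\infty]$ as $x\to-\infty$, then $T(q)=1/(6c)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Compute $p_s(0)$ with the truncation $\LL^{s+5}$. By \eqref{unif}, $p_s(0)\le\exp o(s^{3/2})$. So Lemma \ref{determ}(2) applies, and \eqref{cosh} with $s=N\kappa^2$ gives
\[
\sigma((-\infty,-\kappa^2])\le e^{-N\kappa^3+o(\kappa^3)}\quad\text{for every }N.
\]

(2) First let $q=c\min(x,0)$ with $0<c<\infty$. At $\lambda=-\kappa^2$ we have $m_+=-\kappa$. The boundary value of $m_-$ is expressed through $\operatorname{Bi}\pm i\operatorname{Ai}$ at the point $\kappa^2c^{-2/3}$. The Airy asymptotics give $m_-\sim-\kappa$ and $\im m_-=\exp(-\frac4{3c}\kappa^3+o(\kappa^3))$. The density of $\sigma$ has the same exponential rate, so $T(q)=1/(6c)$. By the Feynman--Kac formula, $h_q$ decreases when $q$ increases. Adding a constant to $q$ does not change the upper limit in \eqref{Theat}. The general case follows by comparison.
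\end{proof}

We end with some comments on the scope of these results.

\begin{remark}
Corollary \ref{cor}(1) covers every $q\in X$ with $\LL_q$ bounded below. It also covers almost every sample of white noise on $\R_-$, for which $\LL_q$ is not bounded below. Indeed, the $H^{-1}$ norms of such a sample on unit intervals in $(-A,0)$ are $O(\sqrt{\log A})$. Lemma \ref{riccati} and a partition of unity then give the lower bound $-O(\log^2A)$. By Theorem \ref{main}(4), white noise on $\R_-$, extended by zero, is meromorphic in $x$ at every positive time.
\end{remark}

\begin{remark}
The definition of a natural solution in \cite{GRR} asks for convergence along every $C_0^\infty$ sequence that tends to $q$ in $H^{-1}_{\loc}$. Some restriction on the sequence is needed. The solitons $-2n^2\operatorname{sech}^2(n(x+4n^2))$ tend to zero in $X$, but reach the origin at $t=1$ with depth $2n^2$. Close $C_0^\infty$ approximations behave in the same way. The bound on $M_{T''}(q_n)$ in Theorem \ref{main}(3) excludes this, and it holds automatically if the operators $\LL_{q_n}$ have a common lower bound.
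\end{remark}

\begin{example}[Nonuniqueness of smooth solutions]\label{nonunique}
The limit point assumption in Theorem \ref{unique} cannot be omitted. In the closed first quadrant put
\[
\varrho(k)=\tfrac14\exp\big(-(e^{-i\pi/4}k)^{3/2}-e^{i\pi/4}/k\big).
\]
This function is $O(e^{-c|k|^{3/2}})$, vanishes to infinite order at $0$, and satisfies $|\varrho|\le1/4$. Let $w(\kappa)=\re(i\varrho(i\kappa))$, with positive and negative parts $w_\pm$. For $t\le0$ put
\begin{align*}
\Omega_1(s,t)&=\re\int_0^\infty\varrho(k)e^{iks+8ik^3t}dk+\int_0^\infty w_-(\kappa)e^{-\kappa s+8\kappa^3t}d\kappa,\\
\Omega_2(s,t)&=\int_0^\infty w_+(\kappa)e^{-\kappa s+8\kappa^3t}d\kappa .
\end{align*}
Both are smooth solutions of $\partial_t\Omega+8\partial_s^3\Omega=0$ and decay rapidly, with all derivatives, as $s\to+\infty$. The corresponding Hankel operators satisfy $\HH_l\ge-\pi/4>-1$. By the classical dressing argument \cite{Poppe,Mar}, $u_l=-2\partial_x^2\log\det(1+\HH_l)$ is a smooth solution of KdV on $\R\times(-\infty,0]$, and $u_l(t)$ determines $\Omega_l(\cdot,t)$ as its Marchenko kernel.

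Rotating the contour to the imaginary axis shows that $\Omega_1=\Omega_2$ at $t=0$. Suppose that they agreed at some $t<0$. Testing against even functions of $s$ would give a measure in $\lambda$ that annihilates $\mathcal P$ and whose restriction to $\lambda<0$ is $-w(\kappa)e^{8\kappa^3t}d\kappa\ne0$. This contradicts Lemma \ref{determ}(1). Hence $u_1(-x,-t)$ and $u_2(-x,-t)$ are different smooth solutions on $\R\times[0,\infty)$ with the same initial data.
\end{example}

\begin{remark}
Existence does require some assumption at $+\infty$. Let $P$ be the Hastings--McLeod solution of $P''=yP+2P^3$. It is smooth on $\R$, and $P\sim\sqrt{-y/2}$ as $y\to-\infty$ \cite{HM}. Put $r=(3t)^{-1/3}P(x/(3t)^{1/3})$. Then $w=r'+r^2$ solves KdV for $t>0$, and it is unbounded in $H^{-1}_{\loc}$ as $t\to0$. So $u(x,t)=w(-x,1-t)$ is a smooth solution with $\LL_{u(0)}\ge0$ that blows up at $t=1$. By Theorem \ref{unique}, no solution with these data lives longer.
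\end{remark}

\begin{remark}
Two questions are left open. We have not characterized the tails at $+\infty$, beyond $H^{-1}$, for which a solution exists. We have also not decided whether uniqueness holds among all distributional solutions in $C_tH^{-1}_{\loc}\cap L^2_{\loc}$. Lemma \ref{stab}(3) derives the compatibility of the Lax pair from the equation only under the additional local assumption $u\in L^2_tL^4_x$.
\end{remark}

\end{document}
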